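\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.3in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{conj}{Conjecture}
\newtheorem*{mainA}{Theorem 1}
\newtheorem*{mainB}{Theorem 2}
\newtheorem*{mainC}{Theorem 3}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{On unoriented pairs of isoclinic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

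\begin{abstract}
We prove the unoriented angle conjecture for isoclinic planes of every dimension $m\geq4$: two $m$-planes whose angles all equal $\theta$ minimize area modulo two if and only if $\theta\geq\pi/m$. The proof averages two slicings, and it shows that the Lagrangian catenoid also minimizes area modulo two. At the critical angle, every stationary cycle modulo two asymptotic to the planes is a translate of the planes or of a Lagrangian catenoid. For $m\geq6$ we obtain this classification for all stationary integral varifolds, with no orientation and no cycle condition.
\end{abstract}

\maketitle

\section{Introduction}

The simplest singularity of a minimal submanifold of higher codimension is a point where two sheets cross. Its model is a pair of $m$-planes through the origin, which is determined up to congruence by its principal angles
\[
0\leq\theta_1\leq\cdots\leq\theta_m\leq\pi/2.
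\]
For oriented surfaces, Nance \cite{Nan} and Lawlor \cite{Law89} decided which pairs minimize area. Their angle criterion implies that a pair of distinct planes is minimizing for both choices of relative orientation exactly when $\theta_1+\cdots+\theta_m\geq\pi$. The sufficiency is proved with calibrations, and so it says nothing about non-orientable competitors. The corresponding problem for such competitors goes back to Morgan's work on area-minimizing chains modulo two \cite{Mor82,Mor84}.

\begin{conj}
Two distinct $m$-planes minimize area modulo two if and only if $\theta_1+\cdots+\theta_m\geq\pi$.
\end{conj}

For $m=2$ the condition says that the planes are orthogonal, and this case is due to Morgan \cite{Mor82}. In higher dimensions, the methods of Lawlor \cite{Law91,Law98} give sufficient conditions. We know of no published result that reaches the conjectured bound for transverse planes of dimension $m\geq3$.

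This paper treats \emph{isoclinic} pairs, for which all the angles are equal. The critical pair is
\[
P:=\R^m,\qquad Q:=e^{i\pi/m}\R^m\qquad\text{in }\C^m.
\]
It is the cone at infinity of the Lagrangian catenoid of Harvey and Lawson \cite{HL},
\[
M:=\left\{\zeta u\mid \zeta\in\C,\ u\in S^{m-1},\ \im\zeta^m=1,\ 0<\arg\zeta<\pi/m\right\}.
\]
Our first result settles the isoclinic case in all dimensions $m\geq4$.

\begin{mainA}[Theorem \ref{thm:min} and Corollary \ref{cor:angles}]
Let $m\geq4$. Then $P\cup Q$ and $M$ minimize area modulo two. Two $m$-planes whose angles all equal $\theta>0$ minimize area modulo two if and only if $\theta\geq\pi/m$. More generally, two $m$-planes minimize area modulo two if, for some $l\geq4$, their $l$ largest angles are at least $\pi/l$.
\end{mainA}

As in Lawlor's directed slicing \cite{Law98}, we bound the area from below by counting intersections with the fibers of a map. The holomorphic function $z_1^2+\cdots+z_m^2$ provides a natural map, but its Jacobian exceeds $1$ when $m\leq5$ (see Remark \ref{rmk:single}). We therefore tilt it in two opposite directions. Each of the two new maps increases some areas, but the \emph{average} of their Jacobians is at most $1$. The prototype of such an estimate is the sum of the two projections onto a pair of orthogonal $2$-planes \cite{Mor82}. We do not prove the whole conjecture: the isoclinic case $m=3$, and the pairs with unequal angles not covered by Theorem 1, are not decided here.

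A related problem is to find all minimal submanifolds asymptotic to $P\cup Q$. Imagi, Joyce and Oliveira dos Santos \cite{IJO} proved the uniqueness of Lawlor's necks among exact special Lagrangian submanifolds. Recently Lee \cite{Lee} classified the stationary integral cycles asymptotic to $P\cup Q$ with its special Lagrangian orientation, and Li and Wang \cite{LW} extended this to all transverse pairs with equality in the oriented angle criterion. Both proofs begin by showing that the cycle is calibrated, which requires an orientation. For $m\geq6$ we replace the calibration by a vector field with nonnegative divergence on every $m$-plane. This leads to a maximum principle for arbitrary varifolds.

\begin{mainB}[Theorem \ref{thm:hull}]
Let $m\geq6$. A compactly supported $m$-varifold in $\C^m$ that is stationary outside $P\cup Q$ is supported in $P\cup Q$.
\end{mainB}

The angle $\pi/m$ cannot be decreased, because a compact piece of $M$ joins $e^{i\varepsilon}P$ to $e^{-i\varepsilon}Q$. Testing the first variation with such a field is the usual way to prove maximum principles for varifolds (see \cite{Whi}). Our field is built from a nested family of quadratic cones that runs from $P$ to $Q$.

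The equality cases of the two constructions allow us to remove the orientation from Lee's theorem.

\begin{mainC}[Theorem \ref{thm:unique}]
Let $V$ be a stationary integral $m$-varifold in $\C^m$ asymptotic to $P\cup Q$. Suppose that $m\geq6$, or that $m\geq4$ and $V$ is a cycle modulo two. Then $V$ is a translate of $P\cup Q$ or of a dilation of $M$, with multiplicity one.
\end{mainC}

Section \ref{sec:planes} fixes the notation and defines the two slicing maps. Section \ref{sec:comass} contains three lemmas of linear algebra, from which Theorem 1 is deduced in Section \ref{sec:min}. The vector field is constructed in Section \ref{sec:hull}, and Theorem 3 is proved in Section \ref{sec:unique}.

\section{Isoclinic planes}\label{sec:planes}

We refer to \cite{Fed} for chains modulo two and to \cite{Sim} for varifolds. From now on $m\geq4$.

\subsection{Chains modulo two and varifolds}
We identify a rectifiable $m$-chain modulo two with its underlying rectifiable set. Its mass is then its $\cH^m$-measure, and addition is symmetric difference. A cycle \emph{minimizes area modulo two} if each bounded piece of it has least mass among compactly supported chains with the same boundary. We write $\omega_m$ for the volume of the unit ball in $\R^m$.

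Let $|\Sigma|$ denote the multiplicity one varifold of $\Sigma$. A varifold is \emph{asymptotic to} $P\cup Q$ if its images under $z\mapsto z/R$ converge to $|P|+|Q|$ as $R\to\infty$. An integral varifold is a \emph{cycle modulo two} if its points of odd multiplicity form a chain modulo two without boundary. For an $m$-plane $T$, the symbols $\nabla^T$ and $\dv_T$ denote the gradient and the divergence along $T$.

\subsection{The Lagrangian catenoids}
Put
\[
q(z):=\sum_{j=1}^m z_j^2,\qquad G:=\tfrac12\left(|q|^m-\re q^m\right),\qquad
\cN:=\{\zeta u\mid \zeta\in\C,\ u\in S^{m-1}\}.
\]
The function $G$ is nonnegative and of class $C^1$ on $\C^m$, and $G=(\im q^{m/2})^2$ for either square root. The set $\cN\setminus\{0\}$ is a smooth $(m+1)$-manifold with metric $|d\zeta|^2+|\zeta|^2|du|^2$. Since $G(\zeta u)=(\im\zeta^m)^2$, for $\lambda>0$ we have
\begin{equation}\label{eq:levels}
\cN\cap\{G=0\}=\bigcup_{j=0}^{m-1}e^{i\pi j/m}P,\qquad
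\cN\cap\{G=\lambda^{2m}\}=\bigcup_{j=0}^{m-1}\lambda e^{i\pi j/m}M.
\end{equation}

Let $D$ be the open set on which $q=r^2e^{2i\gamma}$ with $r>0$ and $\vartheta:=m\gamma\in(-\pi,2\pi)$. The interval for $2\gamma$ is shorter than $2\pi$, so $r$ and $\gamma$ are smooth on $D$. Define
\[
\sqrt q:=re^{i\gamma},\qquad w:=\frac{r^me^{i\vartheta}}{m},\qquad \hat z:=\frac z{\sqrt q},\qquad \sigma:=|\im\hat z|^2.
\]
The identity $q(\hat z)=1$ means that $\re\hat z\perp\im\hat z$ and $|\re\hat z|^2=1+\sigma$. Also $D\cap\cN=\{\sigma=0\}$.

\subsection{Two slicing maps}
We fix the constants
\begin{equation}\label{eq:const}
b:=\frac1{\sqrt{2m-5}},\qquad
a:=\begin{cases}\frac45 b&\text{if }m=4,\\ b&\text{if }m\geq5,\end{cases}\qquad \kappa:=ab.
\end{equation}
On $D$ let $n:=1+(1+b^2)\sigma$, and define $\Psi^\pm=(F^\pm,u^\pm):D\to\R\times S^{m-1}$ by
\[
F^\pm:=e^{-3\sigma/2}\left(\re w\pm a\im w\right),\qquad
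u^\pm:=\frac{\re\hat z\mp b\im\hat z}{\sqrt n}.
\]
The pull-back of the volume form of the cylinder is
\[
\Omega^\pm:=dF^\pm\wedge(u^\pm)^*\vol_{S^{m-1}}.
\]
With $\delta:=\arctan a<\pi/4$, set
\[
D^\pm:=\left\{z\in D\mid -\tfrac\pi2<\vartheta\mp\delta<\tfrac{3\pi}2\right\}.
\]
Both sets contain $M$ and $(P\cup Q)\setminus\{0\}$. Since $F^\pm$ is a bounded function times $r^m\cos(\vartheta\mp\delta)$, the extension of $F^\pm|_{D^\pm}$ by zero is continuous on $\C^m$.

For an $m$-plane $T$ with unit $m$-vector $\xi$, let $J^\pm(z,T):=|\Omega^\pm_z(\xi)|$ if $z\in D^\pm$, and $J^\pm(z,T):=0$ otherwise. We write
\[
\cJ:=\tfrac12\left(J^++J^-\right).
\]

\begin{lemma}\label{lem:onN}
Let $z\in D\cap\cN$, and let $T$ be an $m$-plane tangent to $\cN$ at $z$. If $\cJ(z,T)=1$, then $d\im w$ vanishes on $T$. The converse holds if $z\in D^+\cap D^-$.
\end{lemma}

\begin{proof}
At $z=\zeta u$ with $\zeta=\sqrt q$ we have $w=\zeta^m/m$, $u^\pm=u$ and $F^\pm=\re w\pm a\im w$. The metric of $\cN$ is $r^{2-2m}|dw|^2+r^2|du|^2$. Let $\nu_1,\nu_2$ be the components of a unit normal of $T$ in $T_z\cN$ along the directions of $\re w$ and $\im w$. Then $|\Omega^\pm(\xi)|=|\nu_2\mp a\nu_1|$. The mean of these two numbers is $\max\{|\nu_2|,a|\nu_1|\}$. Since $a<1$, it is at most $1$, with equality exactly when $|\nu_2|=1$.
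\end{proof}

\begin{prop}\label{prop:count}
Let $\Sigma_0$ be a bounded piece of $P\cup Q$ or of $M$. If $\Sigma$ is a compactly supported chain modulo two with $\partial\Sigma=\partial\Sigma_0$, then
\[
\int_\Sigma\cJ(z,T_z\Sigma)\,d\cH^m\geq\cH^m(\Sigma_0).
\]
\end{prop}

\begin{proof}
For $\varepsilon>0$, extend the map $(F^\pm-\varepsilon)_+u^\pm$ from $D^\pm$ to $\C^m$ by zero. It vanishes near every point outside $D^\pm$, so it is locally Lipschitz. It sends $\Sigma+\Sigma_0$ to a compactly supported $m$-cycle modulo two in $\R^m$, and such a cycle is zero. The same holds with $-F^\pm$ in place of $F^\pm$. Letting $\varepsilon\to0$, we see that almost every fiber of $\Psi^\pm|_{D^\pm}$ meets $\Sigma+\Sigma_0$ in an even number of points.

Each $\Psi^\pm$ is injective on $\Sigma_0\setminus\{0\}$. Indeed, $u^\pm(\zeta u)=u$, while $mF^\pm$ equals $|z|^m$ on $P$, equals $-|z|^m$ on $Q$, and equals $\re\zeta^m\pm a$ on $M$. Hence almost every fiber that meets $\Sigma_0$ also meets $\Sigma$. The area formula gives $\int_\Sigma J^\pm\geq\int_{\Sigma_0}J^\pm$. Finally, $\im w$ is constant on $\Sigma_0\setminus\{0\}$, so $\cJ=1$ there by Lemma \ref{lem:onN}.
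\end{proof}

\section{Computations on comass}\label{sec:comass}

The comass $\|\phi\|$ of a form is its maximum on unit simple vectors. We begin with a version of the torus lemma (see \cite{DHM}) and include its short proof.

\begin{lemma}\label{lem:torus}
Let $W$ be a Euclidean space, and let $\phi=dx\wedge\phi_1+dy\wedge\phi_2$ on $\R^2\oplus W$, where $\phi_1,\phi_2$ are $j$-forms on $W$ and $j\geq2$. Then $\|\phi\|$ is attained at some $v\wedge\xi'$, with $v\in\R^2$ a unit vector and $\xi'$ a unit simple $j$-vector of $W$.
\end{lemma}

\begin{proof}
Apply the singular value decomposition to the projection of a $(j+1)$-plane to $\R^2$. We obtain an orthonormal basis
\[
\cos\alpha_1\,e_1+\sin\alpha_1\,g_1,\quad \cos\alpha_2\,e_2+\sin\alpha_2\,g_2,\quad g_3,\ \dots,\ g_{j+1},
\]
with $\alpha_1,\alpha_2\in[0,\pi/2]$ and unit vectors $e_i\in\R^2$, $g_i\in W$. On this basis $\phi$ takes the value
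\[
\cos\alpha_1\sin\alpha_2\,\phi(e_1,g_2,g_3,\dots)+\sin\alpha_1\cos\alpha_2\,\phi(g_1,e_2,g_3,\dots).
\]
The two coefficients are nonnegative, and their sum is $\sin(\alpha_1+\alpha_2)\leq1$.
\end{proof}

\begin{lemma}\label{lem:product}
Let $l\geq1$ and $0<(2l-1)b^2\leq1$. For real $\varphi_1,\dots,\varphi_l$, define $A$ and $B$ by
\[
A\pm B=\prod_{j=1}^l(\cos\varphi_j\pm b\sin\varphi_j).
\]
Then $A^2+B^2\leq1$.
\end{lemma}

\begin{proof}
Define $A_j,B_j$ in the same way from the first $j$ factors, and put
\[
\lambda_j:=\frac{1+b^2}{jb^2}-1.
\]
The hypothesis gives $\lambda_j\geq1\geq b^2$ for $j\leq l$. It therefore suffices to show that $A_j^2+\lambda_jB_j^2\leq1$. For $j=1$ this is an equality. For $j<l$, write $c=\cos\varphi_{j+1}$ and $s=\sin\varphi_{j+1}$. Then $A_{j+1}=cA_j+bsB_j$ and $B_{j+1}=cB_j+bsA_j$, and so
\begin{align*}
&(A_j^2+\lambda_jB_j^2)-(A_{j+1}^2+\lambda_{j+1}B_{j+1}^2)\\
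&\quad=(\lambda_j-\lambda_{j+1})c^2B_j^2-2b(1+\lambda_{j+1})csA_jB_j+(1-b^2\lambda_{j+1})s^2A_j^2+(\lambda_j-b^2)s^2B_j^2\\
&\quad=\frac{1+b^2}{j(j+1)b^2}\,(cB_j-jbsA_j)^2+(\lambda_j-b^2)s^2B_j^2\geq0.\qedhere
\end{align*}
\end{proof}

For complex linear forms $\alpha=\sum\alpha_jdz_j$ and $\beta=\sum\beta_jdz_j$, we write $\langle\alpha,\beta\rangle=\sum\alpha_j\bar\beta_j$.

\begin{lemma}\label{lem:four}
Let $\alpha,\beta$ be complex linear forms on $\C^2$ with $|\alpha_1\beta_2-\alpha_2\beta_1|=1$. For $c_1,c_2\in\C$ and $h\in\R$, set
\[
\Theta=\tfrac12\re(c_1\,\alpha\wedge\beta)+\tfrac12\re(c_2\,\alpha\wedge\bar\beta)+h\re\beta\wedge\im\beta
\]
and $L=h\langle\beta,\beta\rangle+\re\left(c_2\langle\alpha,\beta\rangle\right)$. Then
\begin{equation}\label{eq:exact}
\|\Theta\|=\tfrac12\sqrt{|c_1|^2+L^2}+\tfrac12\sqrt{|c_2|^2+L^2}.
\end{equation}
Consequently, for $0\leq k<1$,
\begin{equation}\label{eq:CS}
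\|\Theta\|^2\leq\frac{|c_1|^2}{2(1+k)}+\frac{|c_2|^2}{2(1-k)}+\frac{L^2}{1-k^2}.
\end{equation}
\end{lemma}

\begin{proof}
The last two terms of $\Theta$ form a real $(1,1)$-form $\frac i2\sum H_{jl}\,dz_j\wedge d\bar z_l$. In the basis $\alpha,\beta$, its Hermitian matrix has diagonal entries $0,h$ and upper right entry $c_2/2i$. Thus $\tr H=L$ and $\det H=-|c_2|^2/4$, and the eigenvalues of $H$ differ by $\sqrt{|c_2|^2+L^2}$. In unitary coordinates that diagonalize $H$, ordered suitably,
\begin{align*}
\Theta={}&\tfrac12\re(c_1'\,dz_1\wedge dz_2)+\tfrac L2\,(dx_1\wedge dy_1+dx_2\wedge dy_2)\\
&+\tfrac12\sqrt{|c_2|^2+L^2}\,(dx_1\wedge dy_1-dx_2\wedge dy_2),
\end{align*}
where $|c_1'|=|c_1|$. The first line is self-dual and the second is anti-self-dual. The unit simple $2$-vectors of $\R^4$ are exactly the sums of a self-dual and an anti-self-dual vector, each of length $1/\sqrt2$. This proves \eqref{eq:exact}. The Cauchy--Schwarz inequality with weights $1\pm k$ gives \eqref{eq:CS}.
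\end{proof}

\section{Minimality modulo two}\label{sec:min}

\begin{thm}\label{thm:min}
For $m\geq4$, both $P\cup Q$ and $M$ minimize area modulo two.
\end{thm}

In view of Proposition \ref{prop:count}, we have to prove that $\cJ\leq1$.

\subsection{A normal form for $\Omega^\pm$}
Fix $z\in D$. The group $O(m)$ acts isometrically on $\C^m$, leaves $F^\pm$ invariant and commutes with $u^\pm$. We may thus assume that
\[
\hat z=(\cosh\tau,\ i\sinh\tau,\ 0,\dots,0),\qquad \tau\geq0.
\]
Then $\sigma=\sinh^2\tau$. We abbreviate
\[
C:=\cosh2\tau=1+2\sigma,\qquad S:=\sinh2\tau=2\sqrt{\sigma(1+\sigma)},
\]
\[
b':=\frac bn,\qquad k:=ab',\qquad \ell:=\frac{3S}{2m},\qquad \Gamma:=e^{-3\sigma/2}n^{-(m-2)/2}.
\]

\begin{lemma}\label{lem:normal}
There are complex linear forms $\alpha,\beta$ in $z_1,z_2$ with
\[
|\alpha_1\beta_2-\alpha_2\beta_1|=1,\qquad \langle\beta,\beta\rangle=C,\qquad \langle\alpha,\beta\rangle=iSe^{i\vartheta},
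\]
such that $\Omega^\pm_z=\Gamma\,\Theta^\pm\wedge\mu^\pm$, where
\begin{align*}
\Theta^\pm&=\re\big((1\mp ia)\alpha\big)\wedge\re\big((1\pm ib')\beta\big)+\ell\,(\cos\vartheta\pm a\sin\vartheta)\re\beta\wedge\im\beta,\\
\mu^\pm&=\bigwedge_{j=3}^m\re\big((1\pm ib)e^{-i\gamma}dz_j\big).
\end{align*}
\end{lemma}

\begin{proof}
For $j\geq3$, the involution $z_j\mapsto-z_j$ fixes $z$ and preserves $F^\pm$, $u_1^\pm$ and $u_2^\pm$. Hence the differentials of these functions at $z$ involve only $z_1$ and $z_2$. Since $z_j=0$, we also have
\[
du_j^\pm=\frac{1}{r\sqrt n}\re\big((1\pm ib)e^{-i\gamma}dz_j\big),\qquad j\geq3.
\]

It remains to compute on $\C^2\times\{0\}$. We use the holomorphic coordinates $(z_1,z_2)=\sqrt q\,(\cos\psi,\sin\psi)$, where $\psi=\varphi+i\tau$ and $\varphi=0$ at $z$. Set
\begin{align*}
\alpha&:=r^{1-m}dw=e^{i(m-1)\gamma}(\cosh\tau\,dz_1+i\sinh\tau\,dz_2),\\
\beta&:=r\,d\psi=e^{-i\gamma}(-i\sinh\tau\,dz_1+\cosh\tau\,dz_2).
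\end{align*}
These forms satisfy the three stated identities. In these coordinates $u^\pm$ is the unit vector of $\R^2$ with polar angle $\varphi^\pm=\varphi\mp\arctan(b\tanh\tau)$. Therefore
\[
r\,d\varphi^\pm=r\,(d\varphi\mp b'd\tau)=\re\big((1\pm ib')\beta\big).
\]
Since $d\sigma=S\,d\tau=(S/r)\im\beta$, we obtain
\[
dF^\pm=e^{-3\sigma/2}r^{m-1}\Big(\re\big((1\mp ia)\alpha\big)-\ell\,(\cos\vartheta\pm a\sin\vartheta)\im\beta\Big).
\]
Now substitute in $\Omega^\pm_z=dF^\pm\wedge d\varphi^\pm\wedge du_3^\pm\wedge\cdots\wedge du_m^\pm$.
\end{proof}

\begin{rmk}\label{rmk:trace}
The quantity $L$ in \eqref{eq:exact} and \eqref{eq:CS} is the trace of the Hermitian matrix $H$. Since the off-diagonal entry of $H$ in the basis $\alpha,\beta$ is $c_2/2i$, the pairing in the definition of $L$ in Lemma \ref{lem:four} must be taken with the factor $1/i$. That is, Lemma \ref{lem:four} is to be read, and is used below, with
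\begin{equation}\label{eq:trace}
L=\tr H=h\langle\beta,\beta\rangle+\re\big(-ic_2\langle\alpha,\beta\rangle\big).
\end{equation}
For the forms of Lemma \ref{lem:normal} this gives $L=hC+S\re(c_2e^{i\vartheta})$.
\end{rmk}

\subsection{The Jacobian estimate}
Define
\begin{align*}
\mathcal E&:=1+\frac{S^2}{1-k^2}\Big(1-k+\frac{3C}{2m}\Big)^2,\\
\mathcal O&:=\frac{1}{1-k^2}\left(a^2+b'^2+2k^2+S^2\Big(a+b'+\frac{3aC}{2m}\Big)^2\right).
\end{align*}

\begin{lemma}\label{lem:EO}
For every unit simple $m$-vector $\xi$,
\[
\tfrac12\left(|\Omega^+_z(\xi)|+|\Omega^-_z(\xi)|\right)\leq\Gamma\sqrt{\max\{\mathcal E,\mathcal O\}}.
\]
\end{lemma}

\begin{proof}
We must bound the comass of $\frac12(\Omega^++\Omega^-)$ and that of $\frac12(\Omega^+-\Omega^-)$. Apply Lemma \ref{lem:torus} successively to the coordinate lines of $z_m,\dots,z_3$, each regarded as a real plane. It shows that either comass equals $\Gamma\|\Theta\|$ for a form
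\[
\Theta=\tfrac12(A+B)\,\Theta^++\tfrac12(A-B)\,\Theta^-.
\]
Here $A$ and $B$ are as in Lemma \ref{lem:product} with $l=m-2$, except that they are interchanged in the case of the difference. By \eqref{eq:const} we have $(2l-1)b^2=1$, so $A^2+B^2\leq1$ in both cases.

The form $\Theta$ is of the type in Lemma \ref{lem:four}, with
\[
c_1=A(1+k)+iB(b'-a),\quad c_2=A(1-k)-iB(a+b'),\quad h=\ell\,(A\cos\vartheta+aB\sin\vartheta).
\]
By \eqref{eq:trace},
\[
L=AS\Big(1-k+\frac{3C}{2m}\Big)\cos\vartheta+BS\Big(a+b'+\frac{3aC}{2m}\Big)\sin\vartheta.
\]
Thus $L^2$ is at most the sum of the squares of the coefficients of $\cos\vartheta$ and $\sin\vartheta$. Moreover,
\[
\frac{|c_1|^2}{2(1+k)}+\frac{|c_2|^2}{2(1-k)}=A^2+B^2\,\frac{a^2+b'^2+2k^2}{1-k^2}.
\]
Hence \eqref{eq:CS} yields $\|\Theta\|^2\leq A^2\mathcal E+B^2\mathcal O\leq\max\{\mathcal E,\mathcal O\}$.
\end{proof}

\begin{prop}\label{prop:J}
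We have $\cJ(z,T)\leq1$ for all $z$ and $T$. If equality holds, then $z\in D\cap\cN$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:EO}, it suffices to show that $\max\{\mathcal E,\mathcal O\}\leq\Gamma^{-2}$, with strict inequality for $\sigma>0$.

For $m=4$ we have $n^{m-2}=(1+\frac43\sigma)^2$. For $m\geq5$ we have $n^{m-2}\geq(1+\sigma)^3\geq(1+\frac43\sigma)^2$. Expanding the exponential gives
\begin{equation}\label{eq:Gamma}
\Gamma^{-2}\geq\left(1+\tfrac43\sigma\right)^2e^{3\sigma}\geq1+\tfrac{17}3\sigma+14\sigma^2+21\sigma^3+20\sigma^4.
\end{equation}
In every dimension, \eqref{eq:const} implies
\[
a\leq\frac4{5\sqrt3},\qquad b'\leq\frac1{\sqrt3},\qquad k\leq\kappa\leq\frac4{15},\qquad \frac1{1-k^2}\leq\frac{225}{209}.
\]

We first estimate $\mathcal E$. Since $k=\kappa/n\geq\kappa-\kappa(1+b^2)\sigma$,
\[
1-k+\frac{3C}{2m}\leq\Big(1-\kappa+\frac3{2m}\Big)+\Big(\kappa(1+b^2)+\frac3m\Big)\sigma.
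\]
Both brackets are at most $\frac{10}9$. For $m=4$ they equal $\frac{133}{120}$ and $\frac{199}{180}$. For $m\geq5$ the second is at most $\frac6{25}+\frac35$, and the bound for the first is equivalent to $4m^2-46m+135\geq0$, which holds for all real $m$. As $4\cdot\frac{100}{81}\cdot\frac{225}{209}<\frac{16}3$, we find
\[
\mathcal E\leq1+\tfrac{16}3\,\sigma(1+\sigma)^3.
\]
Together with \eqref{eq:Gamma}, this gives
\[
\Gamma^{-2}-\mathcal E\geq\sigma\left(\tfrac13-2\sigma+5\sigma^2\right).
\]
The quadratic factor has negative discriminant, so the right side is positive for $\sigma>0$.

For $\mathcal O$, we use $a^2+b'^2+2k^2\leq\frac{155}{225}$ and
\[
a+b'+\frac{3aC}{2m}\leq\frac1{\sqrt3}\Big(\frac{21}{10}+\frac35\sigma\Big)\leq\frac{21}{10\sqrt3}\Big(1+\frac\sigma3\Big).
\]
Since $\frac{155}{209}<\frac34$ and $4\cdot\frac{441}{300}\cdot\frac{225}{209}<\frac{20}3$, it follows that
\[
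\mathcal O\leq\tfrac34+\tfrac{20}3\,\sigma(1+\sigma)\left(1+\tfrac\sigma3\right)^2\leq\tfrac34+\tfrac{20}3\sigma+12\sigma^2+6\sigma^3+\sigma^4.
\]
Hence $\Gamma^{-2}-\mathcal O\geq\frac14-\sigma+2\sigma^2>0$.
\end{proof}

\begin{rmk}\label{rmk:single}
Suppose that we take $a=b=0$ and omit the factor $e^{-3\sigma/2}$. Then the two maps coincide, and by \eqref{eq:exact} the comass at $\vartheta=0$ is $\cosh2\tau/\cosh^{m-2}\tau$. For $m\leq5$ this exceeds $1$ when $\tau>0$ is small. The tilt replaces the coefficient $1$ of $S$ by $1-k$, and this gain makes the dimensions $4$ and $5$ accessible.
\end{rmk}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:min}]
Let $\Sigma_0$ and $\Sigma$ be as in Proposition \ref{prop:count}. By Proposition \ref{prop:J},
\[
\cH^m(\Sigma)\geq\int_\Sigma\cJ\,d\cH^m\geq\cH^m(\Sigma_0).\qedhere
\]
\end{proof}

\begin{cor}\label{cor:angles}
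Let $4\leq l\leq m$. If the $l$ largest angles between two $m$-planes in $\R^N$ are at least $\pi/l$, then the pair minimizes area modulo two. If the pair has exactly $l$ nonzero angles, all equal to $\theta$, then it minimizes area modulo two if and only if $\theta\geq\pi/l$.
\end{cor}

\begin{proof}
Let $K\subset\C^l\times\R^{m-l}$ be the product of the critical pair in $\C^l$ with $\R^{m-l}$. Slicing a competitor by the projection to $\R^{m-l}$ and applying Theorem \ref{thm:min} to the slices, we see that $K$ minimizes area modulo two.

Now let $\Sigma$ span the unit spheres of the given planes. After an orthogonal projection, we may assume that it lies in the span of the planes. This span is an orthogonal sum of a line for each zero angle and a $2$-plane for each nonzero angle. On the $j$-th such $2$-plane, take coordinates $x_j,y_j$ along the unit principal vectors of the two $m$-planes. The metric there is
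\[
dx_j^2+dy_j^2+2c_j\,dx_jdy_j,\qquad c_j=\cos\theta_j.
\]

Regard the area of $\Sigma$ as a function of the parameters $c_j\in[-1,1]$. We claim that it is concave in each of them. Fix a tangent plane and interior values of the parameters. Changing $c_j$ by $\varepsilon$ multiplies the Gram determinant by
\[
\big(1+\varepsilon\langle dx_j,dy_j\rangle\big)^2-\varepsilon^2|dx_j|^2|dy_j|^2,
\]
where the products are those of the tangent plane. This polynomial is concave in $\varepsilon$, and so is its square root. The claim follows by integration, and by continuity at the endpoints.

The area of $\Sigma$ is therefore at least its value at some choice of parameters with $c_j=\pm\cos(\pi/l)$ for the $l$ largest angles and $c_j=\pm1$ for the other nonzero angles. The corresponding semidefinite metric is induced by a linear map to $\C^l\times\R^{m-l}$ that takes the two planes isometrically to the two planes of $K$. The image of $\Sigma$ has mass at least $2\omega_m$. This proves the first assertion.

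If exactly $l$ angles are nonzero and they equal $\theta<\pi/l$, then the angles sum to less than $\pi$. By \cite{Law89}, for one choice of orientations there is an integral competitor of smaller mass. Its reduction modulo two shows that the pair is not minimizing.
\end{proof}

\section{A maximum principle}\label{sec:hull}

In this section $m\geq6$, and $U:=\C^m\setminus(P\cup Q)$.

\begin{thm}\label{thm:hull}
Let $V$ be a compactly supported $m$-varifold in $\C^m$ that is stationary in $U$. Then $\|V\|(U)=0$.
\end{thm}

\subsection{Nested quadratic cones}
For $t\in[0,\pi]$ and $z\in\C^m$, we write
\[
s=\sin t,\qquad c=\cos t,\qquad z=e^{it/m}(x+iy),\quad x,y\in\R^m.
\]
For fixed $z$ we have $\partial_tx=y/m$ and $\partial_ty=-x/m$. For $0<t<\pi$, define
\[
g(t,z):=x\cdot y+\frac cs|y|^2,\qquad \Delta:=|x|^2+(m-1-c^2)\frac{|y|^2}{s^2}.
\]

\begin{lemma}\label{lem:t}
For each $z\in U$ there is a unique $t=t(z)\in(0,\pi)$ with $g(t,z)=0$. This function is smooth and satisfies
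\begin{equation}\label{eq:gradt}
\nabla t=\frac m\Delta\,e^{it/m}\Big(y+i\Big(x+\frac{2c}sy\Big)\Big),\qquad |\nabla t|\leq\frac{2m}{|z|}.
\end{equation}
The function $\rho:=|z|\sin t(z)$ extends by zero to a Lipschitz function on $\C^m$, and $|y|\leq\rho$.
\end{lemma}

\begin{proof}
The function $sg=y\cdot(sx+cy)$ is continuous in $t\in[0,\pi]$. It equals $\dist(z,P)^2$ at $t=0$ and $-\dist(z,Q)^2$ at $t=\pi$, so $g$ has a zero. At every zero,
\[
-m\,\partial_tg=|x|^2-|y|^2+\frac{2c}s\,x\cdot y+\frac{m|y|^2}{s^2}=\Delta>0.
\]
This gives uniqueness, smoothness and the formula for $\nabla t$. Since $\Delta\geq|x|^2+4|y|^2/s^2\geq|z|^2$, we obtain
\[
|\nabla t|\leq\frac m\Delta\Big(|x|+\frac{3|y|}s\Big)\leq\frac{2m}{\sqrt\Delta}\leq\frac{2m}{|z|}.
\]
The equation $g=0$ implies $|c||y|\leq s|x|$, and hence $|y|\leq s|z|$.

For $z\in P\setminus\{0\}$ we have
\[
y\cdot(sx+cy)=-|z|^2\sin\frac tm\,\sin\frac{(m-1)t}m,
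\]
which vanishes in $[0,\pi]$ only at $t=0$. Thus $t\to0$ at the points of $P\setminus\{0\}$. Likewise $t\to\pi$ at the points of $Q\setminus\{0\}$. So the extension of $\rho$ is continuous, and it is Lipschitz because $|\nabla\rho|\leq2m+1$ on $U$.
\end{proof}

\begin{lemma}\label{lem:cutoff}
Let $V$ be an $m$-varifold in $\C^m$ that is stationary in $U$. Let $Y$ be a smooth vector field on $U$ with bounded support, such that $|Y|/\rho$ and $|DY|$ are bounded. Then $\int_{\{z\in U\}}\dv_TY\,dV=0$.
\end{lemma}

\begin{proof}
Choose a smooth function $\chi$ that equals $0$ on $[0,1]$ and $1$ on $[2,\infty)$. The field $\chi(\rho/\varepsilon)Y$ has compact support in $U$. The term of its divergence that contains $\chi'$ is uniformly bounded and vanishes outside $\{\varepsilon\leq\rho\leq2\varepsilon\}$. Now let $\varepsilon\to0$ and apply dominated convergence.
\end{proof}

\subsection{The vector field}
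With $t=t(z)$, we define on $U$
\[
X:=s(s+ic)\,z+m\,e^{it/m}\,iy.
\]
By Lemma \ref{lem:t}, $|DX|$ is bounded, and
\begin{equation}\label{eq:Xsize}
|X|\leq(m+1)\rho,\qquad 0\leq X\cdot z=s^2|z|^2+m|y|^2\leq(m+1)\rho^2.
\end{equation}
Here the dot denotes the real inner product.

\begin{prop}\label{prop:div}
For all $z\in U$ and all $m$-planes $T$, we have $\dv_TX\geq0$. If equality holds, then
\begin{itemize}
\item[(1)] $z\in\cN$,
\item[(2)] $iz\cdot\nabla^Tt=ms^2$,
\item[(3)] $\nabla^TG=0$, provided that $t\neq\pi/2$.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $e^{it/m}i\R^m$. The derivative of the formula for $X$ with respect to $t$, at fixed $z$, is
\[
e^{it/m}\Big(\big(2sc+i(c^2-s^2)\big)(x+iy)-y-ix\Big)=2e^{it/m}(c-is)(sx-cy).
\]
If $\nabla^Tt=0$, then $\dv_TX=ms^2+m\tr_T\Pi>0$. Otherwise write $\nabla^Tt=p\nu$, where $p>0$ and $\nu=e^{it/m}(\xi+i\eta)\in T$ is a unit vector with $\xi,\eta\in\R^m$. Since $\tr_T\Pi\geq|\eta|^2$,
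\begin{equation}\label{eq:div1}
\dv_TX\geq ms^2|\xi|^2+m(1+s^2)|\eta|^2+2p\,(sx-cy)\cdot(c\xi-s\eta).
\end{equation}
By \eqref{eq:gradt}, the relation $p=\nu\cdot\nabla t$ can be written as
\[
0=\frac{2p^2\Delta}m-2p\Big(y\cdot\xi+\Big(x+\frac{2c}sy\Big)\cdot\eta\Big).
\]
Add this to \eqref{eq:div1} and put $v:=(1+c^2)y/s$. We get
\[
\dv_TX\geq ms^2|\xi|^2+2ps\,(cx-v)\cdot\xi+m(1+s^2)|\eta|^2-2p\big((1+s^2)x+cv\big)\cdot\eta+\frac{2p^2\Delta}m.
\]
We complete the squares in $\xi$ and $\eta$, using
\[
|cx-v|^2+\frac{|(1+s^2)x+cv|^2}{1+s^2}=2|x|^2+\frac{2|v|^2}{1+s^2}.
\]
The result is
\begin{align*}
\dv_TX\geq{}&m\Big|s\xi+\frac pm(cx-v)\Big|^2+m(1+s^2)\Big|\eta-\frac pm\Big(x+\frac{cv}{1+s^2}\Big)\Big|^2\\
&+\frac{2p^2|y|^2}{ms^2}\Big(m-1-c^2-\frac{(1+c^2)^2}{1+s^2}\Big).
\end{align*}
Since $c^2<1$, the last bracket is greater than $m-6\geq0$. Hence $\dv_TX\geq0$.

Suppose that equality holds. Then $y=0$, which is (1). The two squares vanish as well, and $|\nu|=1$ gives
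\[
p=\frac{ms}{|x|},\qquad \nu=e^{it/m}(-c+is)\frac x{|x|}.
\]
This proves (2). Equality in \eqref{eq:div1} means that $T\cap\nu^\perp\subset e^{it/m}\R^m$. If $c\neq0$, orthogonality to $\nu$ then forces $T\cap\nu^\perp=e^{it/m}x^\perp$. The differential $dw=(\sqrt q)^{m-2}\sum z_jdz_j$ vanishes on this space, and $dw(\nu)=-|x|^{m-1}$ is real. Since $G=(m\im w)^2$, we obtain (3).
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:hull}]
As $V$ has compact support, Lemma \ref{lem:cutoff} applies to $X$ after a cutoff at infinity. So equality holds in Proposition \ref{prop:div} for $V$-almost every $(z,T)$ with $z\in U$.

Next apply the same lemma to $\phi(t)\,iz$, where $\phi\in C_c^\infty(0,\pi)$. Multiplication by $i$ is skew-symmetric, so part (2) of the proposition gives
\[
\int_U\phi'(t)\sin^2t\,d\|V\|=0.
\]
Thus the image under $t$ of the measure $\sin^2t\,d\|V\|$ on $U$ equals $\lambda\,dt$ for a constant $\lambda\geq0$. It follows that
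\[
\|V\|(U)=\lambda\int_0^\pi\frac{dt}{\sin^2t}.
\]
The mass is finite and the integral diverges. Hence $\lambda=0$ and $\|V\|(U)=0$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{thm}\label{thm:unique}
Let $V$ be a stationary integral $m$-varifold in $\C^m$ asymptotic to $P\cup Q$. Assume one of the following:
\begin{itemize}
\item[(a)] $m\geq4$ and $V$ is a cycle modulo two,
\item[(b)] $m\geq6$.
\end{itemize}
Then, after a translation, $V=|P|+|Q|$ or $V=|\lambda M|$ for some $\lambda>0$.
\end{thm}

\subsection{The ends}
We use the following consequence of the theorem of Allard and Almgren \cite{AA}. Let $m\geq3$, and let $V$ be a stationary integral varifold asymptotic to $P\cup Q$. Then, outside a compact set, $V$ consists of two smooth graphs of multiplicity one. They are given by maps $f_E$ from the complement of a ball in $E$ to $E^\perp$, for $E\in\{P,Q\}$, and
\begin{equation}\label{eq:ends}
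f_E(x)=a_E+O(|x|^{2-m}),\qquad Df_E(x)=O(|x|^{1-m})
\end{equation}
for some $a_E\in E^\perp$. See \cite[Theorem 3.3]{Lee} and the first step in the proof of \cite[Lemma 2.1]{LW}, which involve only the varifold. Since $P$ and $Q$ are transverse, we may translate $V$ so that $a_P=a_Q=0$.

\begin{lemma}\label{lem:rigid}
Let $V$ be a stationary integral varifold asymptotic to $P\cup Q$. If $z\in\cN$ and $\nabla^TG(z)=0$ for $V$-almost every $(z,T)$, then $V=|P|+|Q|$ or $V=|\lambda M|$ for some $\lambda>0$.
\end{lemma}

\begin{proof}
Since $\nabla^TG=0$, the varifold $\phi(G)V$ is stationary for every nonnegative $C^1$ function $\phi$. By approximation, the restriction of $V$ to $G^{-1}(I)$ is a stationary integral varifold for every interval $I$. If it is nonzero, its density at infinity is at least $1$ by monotonicity. The density of $V$ at infinity is $2$, so $G$ takes at most two values on the support of $V$.

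By \eqref{eq:levels} and the constancy theorem \cite[\S41]{Sim}, $V$ is a finite sum of planes $e^{i\pi j/m}P$ and catenoids $\lambda e^{i\pi j/m}M$ with integer multiplicities. The cone at infinity of such a catenoid is $e^{i\pi j/m}(P\cup Q)$. Only the sums in the statement have the cone $|P|+|Q|$ at infinity.
\end{proof}

\subsection{Proof of the theorem}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We translate $V$ so that $a_P=a_Q=0$ and verify the hypothesis of Lemma \ref{lem:rigid}.

In case (a) we follow the comparison of masses in \cite[Theorem 3.5]{Lee}, with $\cJ$ in place of a calibration. For large $R$, let $V_R$ be obtained from $V$ by removing the two graphs over $\{|x|>R\}$. Apply the first variation formula to the position vector. By \eqref{eq:ends}, its product with the outer conormal is $R+O(R^{3-2m})$. The area element of each boundary component is that of the round sphere times $1+O(R^{2-2m})$. Hence
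\begin{equation}\label{eq:mass}
\|V_R\|(\C^m)=2\omega_mR^m+O(R^{2-m}).
\end{equation}

Over the annuli $\{R\leq|x|\leq2R\}$, attach the graphs of $f_E$ multiplied by a cutoff function that decreases from $1$ to $0$ with gradient $O(1/R)$. Their total area is $2\omega_m((2R)^m-R^m)+O(R^{2-m})$. Together with the reduction of $V_R$ modulo two, they form a chain that spans the spheres of radius $2R$ in $P$ and $Q$. Propositions \ref{prop:count} and \ref{prop:J} now give
\[
\int\cJ\,dV_R\geq2\omega_mR^m-O(R^{2-m}).
\]
By \eqref{eq:mass}, $\int(1-\cJ)\,dV_R\to0$. The integrand is nonnegative, so $\cJ=1$ almost everywhere. Proposition \ref{prop:J} shows that $V$ is concentrated on $D\cap\cN$. Since $V$ is rectifiable, almost all of its tangent planes are tangent to $\cN$. Lemma \ref{lem:onN} then gives $\nabla^TG=0$.

In case (b), choose a smooth function $\chi\geq0$ that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Lemma \ref{lem:cutoff}, applied to $\chi(|z|/R)X$, yields
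\[
\int_{\{z\in U\}}\chi\Big(\frac{|z|}R\Big)\dv_TX\,dV=-\int_{\{z\in U\}}\chi'\Big(\frac{|z|}R\Big)\frac{X\cdot z-X\cdot z^\perp}{R|z|}\,dV,
\]
where $z^\perp$ is the component of $z$ normal to $T$. For $R\leq|z|\leq2R$, both $\rho$ and $|z^\perp|$ are $O(R^{2-m})$ by \eqref{eq:ends} and Lemma \ref{lem:t}. By \eqref{eq:Xsize}, the right side is therefore $O(R^{m-2}R^{4-2m})$, which tends to zero. So $\dv_TX=0$ almost everywhere over $U$.

By Proposition \ref{prop:div}, almost every point of $V$ in $U$ lies in $\cN$ and satisfies $\nabla^Tt\neq0$. Since $V$ is rectifiable, the set $\{t=\pi/2\}$ has measure zero. Hence $\nabla^TG=0$ almost everywhere over $U$. Finally, $P\cup Q\subset\cN$, and $\nabla G=0$ on $P\cup Q$ because $G$ attains its minimum there.

In both cases, Lemma \ref{lem:rigid} gives the conclusion.
\end{proof}

\end{document}
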